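\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\co}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{On the rank of universal quadratic forms over number fields of odd degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every universal quadratic lattice over a totally real number field of fixed odd degree and discriminant $\Delta$ has rank $\gg(\log\Delta)^c$. The constants are effective, and there is no exceptional set of fields. The proof relates the number of variables to the successive minima of the ring of integers along its orbit under the diagonal group.
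\end{abstract}

\maketitle

\section{Introduction}

A totally positive definite quadratic form over a totally real number field $K$ is called universal if it represents every totally positive integer of $K$. Lagrange's sum of four squares is the oldest example. Siegel \cite{Si} proved that sums of squares can be universal only over $\Q$ and $\Q(\sqrt5)$, but some universal form exists over every $K$ by the work of Hsia, Kitaoka and Kneser \cite{HKK}. Let $R(K)$ denote the least rank of a universal quadratic lattice over $K$, which need not be free or classical. A basic problem is to understand how $R(K)$ grows with the discriminant $\Delta_K$.

Over real quadratic fields, large ranks are often necessary \cite{BK1, BK2, KYZ}. Nevertheless there is no growing lower bound valid for all of them, since Kim \cite{Ki} found infinitely many with $R(K)\le 8$.

In higher degree, Kala and Yatsyna \cite{KY2} showed that only finitely many fields of each degree have $R(K)\le3$, and Kitaoka's conjecture on classical ternary forms has now been proved \cite{KKOY}. Fields with large $R(K)$ exist in every degree $d\geq 2$ \cite{Ya2}; see \cite{Ya1, KT} for earlier families. The work closest to ours is that of Oller \cite{Ol}. He proved $R(K)\gg\Delta_K^{1/8}$ for cubic fields with units of all signatures, and a slightly weaker bound for almost all cubic fields of unit signature rank $2$. These lower bounds rest on Yatsyna's method \cite{Ya1}, which requires a totally positive element of small norm in the codifferent. For a general field no such element is known to exist.

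We prove a lower bound that holds for \emph{every} field of odd degree.

\begin{theorem}\label{main}
Let $d\ge3$ be odd. There is an effectively computable constant $c=c(d)>0$ such that
$$R(K)\ge c\,(\log\Delta_K)^{c}$$
for every totally real number field $K$ of degree $d$. The same holds for every order in such a field, with $\Delta_K$ replaced by the discriminant of the order.
\end{theorem}

Equivalently, a universal lattice of rank $r$ can exist only if $\Delta_K\le\exp(Cr^C)$ with $C=C(d)$.

Two related invariants inherit this bound. A totally positive integer is \emph{indecomposable} if it is not a sum of two totally positive integers. A set of totally positive integers is a \emph{criterion set} if every totally positive definite lattice that represents all its elements is universal. Kala, Kr\'asensk\'y and Romeo \cite[Question 6.1]{KKR} asked whether only finitely many fields of a given degree have a criterion set of a given size. In odd degree we get a quantitative answer.

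\begin{cor}\label{corollary}
Let $K$ be totally real of odd degree $d\geq 3$. The size of every criterion set of $K$, and the number of indecomposables of $K$ modulo totally positive units, are $\gg_d(\log\Delta_K)^{c(d)}$.
\end{cor}

Theorem \ref{main} is a special case of a statement in the geometry of numbers. By a \emph{positive map} of rank $N$ into a lattice $\Lambda\subset\R^n$ we mean a free $\Z$-module $L$ of rank $N$ together with a tuple $Q=(Q_1,\dots,Q_n)$ of positive semidefinite quadratic forms on $L\otimes\R$, such that $Q_1+\dots+Q_n$ is positive definite and $Q(L)\subset\Lambda$.

\begin{theorem}\label{geometric}
Let $d\ge 3$ be odd, and let $\Lambda\subset\R^d$ be a lattice such that no nonzero vector of the dual lattice has a vanishing coordinate. Suppose that the image of some positive map of rank $N$ into $\Lambda$ contains $\Lambda\cap\R_{>0}^d$. Then, for every positive diagonal matrix $a$, the ratio of the last to the first successive minimum of $a\Lambda$ is at most $\exp(CN^C)$, where $C=C(d)$ is effectively computable.
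\end{theorem}

The proof begins in Section \ref{sec:upper} with a packing argument, which excludes large gaps in the upper half of the successive minima. This is a higher-dimensional form of the principle that suitable large partial quotients force a large rank \cite{BK2, KT}.

The remaining gaps need a different approach. We consider the dimension of the span of the short vectors of $L$ at a point of the diagonal orbit. If this dimension is almost the same on two successive scales, then the coordinate axes are very close to a set of conjugate algebraic lines of small height (Section \ref{sec:rigid}). Regions with such an approximation, and regions with a large gap, cannot lie side by side along a hyperplane (Section \ref{sec:windows}). Consequently the dimension drops by a fixed factor at every scale (Section \ref{sec:growth}). There are about $\log\log\Delta_K$ scales, and this gives the power of $\log\Delta_K$.

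Treating the successive minima as functions on the diagonal group is the viewpoint of Schmidt and Summerer \cite{SS}. Covering that group by regions attached to short sublattices goes back to McMullen \cite{Mc}.

\section{Preparation: Successive minima}\label{sec:prep}

\subsection{Basic notation}
Throughout, $n\le d$. All implied constants, and all positive constants denoted by $c$ or $C$, are effective and depend only on $d$. Those without a subscript may change from line to line. A hypothesis such as $r\ge Ct$ means that $r/t$ is sufficiently large.

Let $\Lambda\subset\R^n$ be a lattice, and let $\Lambda^*$ be its dual under the standard pairing. A subspace is \emph{rational} if it is spanned by vectors of $\Lambda$. For $x\in\R^n$ we use the mutually dual norms
$$\|z\|_x=\max_i|z_i|e^{-x_i},\qquad\|\delta\|_x^*=\sum_i|\delta_i|e^{x_i}.$$
Let $m_1(x)\le\dots\le m_n(x)$ be the \emph{logarithms} of the successive minima of $\Lambda$ for $\|\cdot\|_x$. They are $1$-Lipschitz in the maximum norm. We define the \emph{gaps} and the \emph{spread} by
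$$g_k=m_{k+1}-m_k\quad(1\le k<n),\qquad\omega=m_n-m_1.$$
If $g_k(x)>0$, the vectors of $\Lambda$ of norm less than $e^{m_{k+1}(x)}$ span a $k$-dimensional space $U_k(x)$, which is locally constant in $x$.

We use three standard facts \cite[Chapter VIII]{Ca}. First,
\begin{equation}\label{mink}
m_1(x)+\dots+m_n(x)=\log\operatorname{covol}\Lambda-(x_1+\dots+x_n)+O(1).
\end{equation}
Second, the logarithmic minima of $\Lambda^*$ are $-m_k(x)+O(1)$, in reverse order. Third, every lattice has a basis whose norms are within a constant factor of its minima. Note also that every point of $\R^n$ is within $\|\cdot\|_x$-distance $ne^{m_n(x)}$ of $\Lambda$.

For a positive map $(L,Q)$ we write $B=(B_1,\dots,B_n)$ for the associated symmetric bilinear map, so that $B(v,v)=Q(v)$ and $2B(L,L)\subset\Lambda$. We put
$$q_x=\sum_ie^{-x_i}Q_i.$$
Multiplying $\Lambda$ and $Q$ by a positive diagonal matrix only translates the variable $x$. We refer to this as \emph{rescaling}.

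\subsection{Sublattices and quotients}

\begin{lemma}\label{subquot}
Let $U$ be a rational subspace of dimension $k$. Let $\mu_1,\dots,\mu_k$ be the logarithmic minima of $\Lambda\cap U$ for $\|\cdot\|_x$, and let $\nu_1,\dots,\nu_{n-k}$ be those of the image of $\Lambda$ in $\R^n/U$ for the quotient norm. If $U=U_k(x)$, or if $\mu_k\le\nu_1+O(1)$, then
$$(m_1(x),\dots,m_n(x))=(\mu_1,\dots,\mu_k,\nu_1,\dots,\nu_{n-k})+O(1).$$
\end{lemma}

\begin{proof}
By Minkowski's second theorem the two lists have the same sum up to $O(1)$, so one-sided inequalities suffice. In the first case $\mu_l=m_l$ and $\nu_l\le m_{k+l}$. In the second case $m_l\le\mu_l$. Lifting vectors from the quotient and reducing them modulo $\Lambda\cap U$ gives $m_{k+l}\le\nu_l+O(1)$.
\end{proof}

\begin{lemma}\label{adapted}
{\rm a)} Let $U\subset\R^n$ have dimension $k$. There is a partition $\{1,\dots,n\}=I\sqcup J$ with $|I|=k$ such that $U$ is the kernel of a map $\phi=(\phi_j)_{j\in J}$ of the form
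\begin{equation}\label{phi}
\phi_j(z)=z_j-\sum_{i\in I}a_{ji}z_i,\qquad|a_{ji}|\le1.
\end{equation}
If $x_i\le x_j$ for all $i\in I$, $j\in J$, then $\|u\|_x\asymp\max_{i\in I}|u_i|e^{-x_i}$ for $u\in U$, and the quotient norm of $z+U$ is $\asymp\max_{j\in J}|\phi_j(z)|e^{-x_j}$.

{\rm b)} If $0<t\le g_k(x)$, then there is $x'$ with $g_k(x')=g_k(x)-t+O(1)$ and $g_l(x')=g_l(x)+O(1)$ for $l\ne k$.
\end{lemma}

\begin{proof}
a) Let $I$ index a Pl\"ucker coordinate of $U$ of largest absolute value. Then \eqref{phi} follows from Cramer's rule. Under the assumption on $x$, the norm $\|z\|_x$ is comparable to the largest of the numbers $|z_i|e^{-x_i}$ and $|\phi_j(z)|e^{-x_j}$. This gives both estimates.

b) Rescale so that $x=0$, and apply a) to $U_k(0)$. Put $x_i'=0$ on $I$ and $x_j'=t$ on $J$. Up to $O(1)$, this leaves the $\mu_l$ unchanged and lowers the $\nu_l$ by $t$. Now use Lemma \ref{subquot}.
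\end{proof}

\section{Gaps in the upper half}\label{sec:upper}

\begin{prop}\label{upper}
Under the assumptions of Theorem \ref{geometric} we have $g_k(x)\ll N^{d-k}$ for all $k>d/2$ and all $x$.
\end{prop}

\begin{proof}
Put $g=g_k(x)$ and $h=m_d(x)-m_{k+1}(x)$. By descending induction on $k$, it is enough to show that
\begin{equation}\label{goal}
g\ll N(1+h).
\end{equation}
We may assume that $g$ is large and, after rescaling, that $x=0$ and $m_d(0)=0$. Let $U=U_k(0)$, let $\pi$ be the projection to $\R^d/U$, and let $|\cdot|$ be the quotient norm.

Some nonzero vector of $\Lambda^*$ annihilates $U$. As its coordinates are nonzero, the standard basis vectors satisfy $0<|\pi e_i|\le1$. Multiply the $i$th coordinate by $|\pi e_i|$ for every $i$, keeping the same norm on the quotient. Then $|\pi e_i|=1$ for the new basis vectors, and no vector has become longer. With $\theta=e^{-g}$, we have in the new maximum norm:
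\begin{itemize}
\item every point of $\R^d$ is within $d$ of $\Lambda$;
\item every point of $U$ is within $d\theta$ of $\Lambda\cap U$;
\item every $\alpha\in\Lambda\setminus U$ satisfies $\|\alpha\|_0\ge|\pi\alpha|/d\gg e^{-h}$, by Lemma \ref{subquot}.
\end{itemize}

Choose $J$ with $|J|=d-k$ so that $|\det(\pi e_j)_{j\in J}|$ is maximal, and let $I$ be its complement. For $i\in I$ write $\pi e_i=-\sum_{j\in J}a_{ji}\pi e_j$. Then $|a_{ji}|\le1$ and $\sum_j|a_{ji}|\ge1$, and $U$ is cut out by the forms \eqref{phi}.

Since $|I|>|J|$, there is $j$ such that $|a_{ji}|\ge1/d$ for two values of $i$. So $\phi_j$ has three coefficients of absolute value at least $1/d$. Two of them, at indices $p$ and $p'$ say, have the same sign. Put $T=(I\cup\{j\})\setminus\{p,p'\}$. The equation $\phi_j(\beta)=0$ shows that
\begin{equation}\label{sign}
\beta_p\ll\max_{i\in T}\beta_i\qquad\text{for all }\beta\in U\cap\R_{\ge0}^d.
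\end{equation}
Moreover, any prescribed values of size $O(1)$ on $T\cup\{p\}$ are attained by a vector of $U$ of size $O(1)$. To see this, solve $\phi_j=0$ for the coordinate $p'$, and then use the other equations \eqref{phi}.

Let $C_0$ be a large constant. Take $\alpha_0\in\Lambda$ within $d$ of the vector with entries $0$ on $T$ and $C_0$ elsewhere. Given $\xi\in[C_0,C_0+1]$, add to $\alpha_0$ a vector of $U$ that makes the $p$th coordinate equal to $\xi$ and the coordinates in $T$ equal to $2d\theta$. This vector is bounded independently of $C_0$. Approximating it by a point of $\Lambda\cap U$, we obtain $\alpha\in\Lambda\cap\R_{>0}^d$ with
$$\|\alpha\|_0\ll1,\qquad\alpha_p=\xi+O(\theta),\qquad\alpha_i\ll\theta\quad(i\in T).$$
Write $\alpha=Q(v_\xi)$ with $v_\xi\in L$.

All $v_\xi$ lie in a ball of radius $O(1)$ for the form $q_0$. This ball can be covered by $e^{O(N(1+h))}$ sets on each of which $q_0(v-w)\le ce^{-h}$. By the box principle there are $\xi,\xi'$ with $|\xi-\xi'|\ge e^{-O(N(1+h))}$ for which $\beta=Q(v_\xi-v_{\xi'})$ has norm at most $ce^{-h}$. For small $c$ this forces $\beta\in U$.

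By the triangle inequality for $Q_i^{1/2}$ we have $\beta_i\ll\theta$ for $i\in T$, and so $\beta_p\ll\theta$ by \eqref{sign}. The triangle inequality for $Q_p^{1/2}$ now gives $|\xi-\xi'|\ll\theta^{1/2}$, and \eqref{goal} follows.
\end{proof}

\section{Windows and frames}\label{sec:windows}

In this and the next two sections, $n\ge3$ and $\Lambda\subset\R^n$ is a lattice with covolume in $[1/2,2]$. We work in the Euclidean space
$$\cA=\{x\in\R^n\mid x_1+\dots+x_n=0\},$$
whose closed balls are denoted by $\cB(x,r)$. On $\cA$ we have $|m_k|\le\omega+O(1)$ by \eqref{mink}. We fix a ball $\cD\subset\cA$ and a number $\rho_0\ge1$, and assume for all $x\in\cD$:
\begin{itemize}
\item[(H1)] $g_k(x)\le\rho_0$ for all $k\ge n/2$;
\item[(H2)] at most one of the gaps $g_k(x)$ exceeds $\rho_0$.
\end{itemize}

\subsection{Definitions}
Let $U$ be a rational subspace of dimension $k$, where $0<k<n$, and let $p_I$ be the Pl\"ucker coordinates of a basis of $\Lambda\cap U$. The \emph{pieces} of $U$ are the affine functions $\log|p_I|-\sum_{i\in I}x_i$ with $p_I\ne0$. Their maximum $h_U(x)$ is convex. Up to $O(1)$ it equals the sum of the logarithmic minima of $\Lambda\cap U$, so that
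\begin{equation}\label{hlower}
h_U(x)\ge-O(1+\omega(x)).
\end{equation}
If $x\in\cD$, $g_k(x)>\rho_0$ and $U=U_k(x)$, then $k<n/2$ by (H1). By (H2) and \eqref{mink},
\begin{equation}\label{hgap}
h_U(x)=-\frac{k(n-k)}n\,g_k(x)+O(\rho_0).
\end{equation}
Fix $C_1$ so that in this situation $h_U(x)\le-C_1\rho_0$ implies $g_k(x)\ge2\rho_0$ and $\omega(x)\asymp-h_U(x)$. We call $U$ a \emph{window} if at some $x\in\cD$ we have $g_k(x)>\rho_0$, $U=U_k(x)$ and $h_U(x)\le-C_1\rho_0$.

Next, let $p^{(1)},\dots,p^{(n)}\in\Lambda\otimes\overline\Z\subset\mathbb C^n$ be linearly independent and form a single orbit under $\operatorname{Gal}(\overline\Q/\Q)$. Here the Galois group acts on the coordinates with respect to a basis of $\Lambda$. Assume that $p^{(j)}_j\ne0$ for all $j$. The \emph{pieces} of this tuple $P$ are
$$\psi_{ij}(x)=\log\bigl|p_i^{(j)}/p_j^{(j)}\bigr|-x_i+x_j\qquad(i\ne j,\ p_i^{(j)}\ne0),$$
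and $h_P$ is their maximum ($-\infty$ if there are none). We call $P$ a \emph{frame} if $h_P$ is negative somewhere. We identify frames that define the same ordered tuple of lines. A frame has \emph{height at most $t$} if its vectors can be chosen with $\prod_j|p_j^{(j)}|\le e^{nt}$. In that case
\begin{equation}\label{prod}
\prod_j\|p^{(j)}\|_x\le\exp\bigl(nt+n\max(h_P(x),0)\bigr)\qquad(x\in\cA).
\end{equation}

\begin{lemma}\label{basic}
Let $x\in\cD$ and $t\ge1$.

{\rm a)} At most one window $U$ satisfies $h_U(x)\le-C_1\rho_0$, and for such a window $\omega(x)\asymp-h_U(x)$. On the set where $\omega(x)\ge C\rho_0$, such a window exists and is locally constant.

{\rm b)} If $P$ is a frame of height at most $t$ and $h_P(x)\le t$, then $\omega(x)\ll t$.

{\rm c)} Let $P,P'$ be two frames as in {\rm b)}. Suppose that for some $j$ all pieces $\psi_{ij}$ of both frames are at most $-Ct$ at $x$. Then $P=P'$.
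\end{lemma}

\begin{proof}
a) Join $x$ to a point as in the definition of the window $U$. By convexity, $h_U\le-C_1\rho_0$ on this segment. The points of the segment where $g_k>\rho_0$ and $U_k=U$ form a nonempty open subset. It is also closed, since $g_k\ge2\rho_0$ on it. Hence $U=U_k(x)$ for the unique $k$ with $g_k(x)>\rho_0$. The remaining assertions follow from \eqref{hgap}.

b) For $0\ne\delta\in\Lambda^*$, the numbers $\la\delta,p^{(j)}\ra$ are conjugate algebraic integers. They are nonzero because the $p^{(j)}$ span $\mathbb C^n$. So their product is a nonzero rational integer, and \eqref{prod} gives $\|\delta\|_x^*\ge e^{-2t}$. Therefore $m_n(x)\le2t+O(1)$, and the claim follows from \eqref{mink}.

c) By b), $\Lambda^*$ has a basis of vectors of norm at most $e^{O(t)}$. If $p=p^{(j)}$ and $p'=p'^{(j)}$ are not proportional, then for two vectors $\delta,\delta'$ of this basis the algebraic integer
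$$\la\delta,p\ra\la\delta',p'\ra-\la\delta',p\ra\la\delta,p'\ra$$
is nonzero. Since $p$ and $p'$ are close to the same axis, its absolute value is at most $e^{O(t)-Ct}\|p\|_x\|p'\|_x$. For every conjugate of the pair $(p,p')$, the corresponding bound holds without the factor $e^{-Ct}$.

Multiply over the Galois orbit of the pair. This orbit has at most $n^2$ elements, and the vectors of each frame occur in it equally often. By \eqref{prod} we obtain a nonzero integer of absolute value at most $e^{O(t)-Ct}<1$, which is absurd.

So $p$ and $p'$ are proportional, and by conjugation $P$ and $P'$ consist of the same lines. Their order is also the same. Indeed, since $h_P$ is negative somewhere, the identity is the only permutation $\sigma$ that maximizes $\prod_j|p^{(j)}_{\sigma(j)}|$, and likewise for $P'$.
\end{proof}

\subsection{Obstacles do not face each other}
A \emph{$t$-obstacle} is a window, or a frame of height at most $t$. Modulo $(1,\dots,1)$, the slope of a piece of a window is $-1_I$ with $0<|I|<n/2$, where $1_I$ is the indicator vector. The slope of a piece of a frame is $e_j-e_i$. These form a finite set of nonzero vectors. The first kind takes two values and the second kind three, and $I$ and its complement cannot both occur. Therefore
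\begin{equation}\label{slopes}
\text{two distinct slopes are parallel only if they are }\pm(e_j-e_i).
\end{equation}
By a \emph{disc} we mean a ball in an affine hyperplane of $\cA$.

\begin{lemma}\label{adjacent}
Let $t\ge\rho_0$ and $r\ge Ct$, and let $Z,Z'$ be $t$-obstacles. Let $\Sigma$ be a disc with centre $w$ and radius $r$, where $\cB(w,r)\subset\cD$. If $h_Z$ is constant on $\Sigma$ with value in $(0,t]$, then $h_{Z'}$ is positive somewhere on $\Sigma$.
\end{lemma}

\begin{proof}
Suppose that $h_{Z'}\le0$ on $\Sigma$, so that $Z\ne Z'$. Let $\psi$ be a piece of $Z$ with $\psi(w)=h_Z(w)$. It attains its maximum on $\Sigma$ at the centre, and so it is constant on $\Sigma$. In particular there are only finitely many possible directions for $\Sigma$.

Call a piece \emph{transversal} if it is not constant on $\Sigma$. All pieces of $Z$ and $Z'$ are at most $t$ on $\Sigma$. Hence the transversal ones are at most $-cr$ on a ball $\cB'$ with centre $w$ and radius $\asymp r$.

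We claim that $\omega(w)\ll t$. If $Z$ is a frame, this is Lemma \ref{basic}b). If $Z$ is a window, all its pieces other than $\psi$ are transversal by \eqref{slopes}. So there is a point $w'$ with $|w'-w|\ll t$ and $h_Z(w')=\psi(w')=-C_1\rho_0$. Then $\omega(w')\ll\rho_0$ by Lemma \ref{basic}a), and the claim follows.

Assume first that $Z'$ is a window. By \eqref{hlower} we have $h_{Z'}(w)\ge-O(t)$, so $Z'$ has a piece $\psi'$ that is not transversal. By \eqref{slopes}, $Z$ is a window, $\psi'$ has the same slope as $\psi$, and all other pieces of $Z'$ are transversal. Since $\psi'<\psi$, we get $h_{Z'}(w')\le-C_1\rho_0$. Now Lemma \ref{basic}a) gives $Z=Z'$, a contradiction.

Assume next that $Z'$ is a frame and $Z$ is a window. Then all pieces of $Z'$ are transversal, and $\omega\ll t$ on $\cB'$ by Lemma \ref{basic}b). But $h_Z\le-cr$ at some point of $\cB'$, and there $\omega\gg r$ by Lemma \ref{basic}a). This is again a contradiction.

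Finally, let both be frames, and let $\psi$ have slope $e_j-e_i$. Choose $l\notin\{i,j\}$. All pieces of both frames with second index $l$ are transversal. Lemma \ref{basic}c) at $w$ gives $Z=Z'$, which is impossible.
\end{proof}

\section{Algebraic approximation of the axes}\label{sec:rigid}

Let $(L,Q)$ be a positive map into $\Lambda$. For a subspace $S\subset L\otimes\Q$ of dimension $s\ge1$, let $f_S(x)$ be the logarithm of the Gram determinant of $q_x$ on $S\cap L$. By the Cauchy--Binet formula, this determinant is a polynomial in the $e^{-x_i}$ with non-negative coefficients. Hence $f_S$ is convex.

\begin{prop}\label{rigid}
Let $t\ge\rho_0$ and $r\ge Ct$. Let $\Omega\subset\cA$ be a convex set that contains a point with $\omega\le t$. Suppose that the closed $r$-neighbourhood of $\Omega$ lies in $\cD$, and that $f_S\le st$ on this neighbourhood. Then there is a frame $P$ of height $O(t)$ with $h_P<0$ on $\Omega$.
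\end{prop}

\begin{proof}
We prove the following local statement, with a fixed constant $c_1$:
\begin{equation}\label{local}
\begin{gathered}
\text{if $x\in\Omega$ and $\omega(x)\le t$, then there is a frame $P$}\\
\text{of height $O(t)$ with }h_P(x)\le-c_1r.
\end{gathered}
\end{equation}
This suffices. If $h_P$ were not negative on all of $\Omega$, there would be $y\in\Omega$ with $h_P(y)=-c_1r/2$. There $\omega(y)\ll t$ by Lemma \ref{basic}b). Applying \eqref{local} at $y$, with $t$ enlarged by a constant factor, gives a frame $P'$ of height $O(t)$ with $h_{P'}(y)\le-c_1r$. But $P'=P$ by Lemma \ref{basic}c), a contradiction.

To prove \eqref{local}, rescale so that $x=0$. Choose a basis $\delta^1,\dots,\delta^n$ of $\Lambda^*$ of size at most $e^{O(t)}$. The dual basis of $\Lambda$ satisfies the same bound. Let $\mathcal E$ consist of the $\delta^k$ and the vectors
$$\delta(u)=\sum_{k=1}^nu^k\delta^k\qquad(u=1,\dots,n^2).$$
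Choose $\delta^0\in\Lambda^*$ with all coordinates in $[Y,2Y]$, where $Y=e^{O(t)}$ exceeds the norm of every vector in $\mathcal E$. Put
$$\hat e_j=e_j/\delta_j^0,\qquad\xi_j(\delta)=\la\delta,\hat e_j\ra\in[-1,1]\qquad(\delta\in\mathcal E).$$
The form $2\la\delta^0,B\ra$ is integral and positive definite, and its quadratic form is comparable to $Yq_0$. Its determinant on $S\cap L$ therefore lies between $1$ and $e^{O(st)}$, and $f_S(0)\ge-O(st)$.

\medskip
\emph{Step 1: clusters of eigenvalues.} Put $\varepsilon=1/(20n)$ and $T=r/n$, and fix $j$. Let $y$ have $j$th coordinate $(n-1)T$ and all other coordinates $-T$. Then
$$q_y=e^{-(n-1)T}Q_j+e^T(q_0-Q_j).$$
Diagonalize $q_0-Q_j$ with respect to $q_0$ on $S\otimes\R$. The eigenvalues lie in $[0,1]$. Let $W_j$ be the sum of the eigenspaces with eigenvalue at most $e^{-\varepsilon T}$, and let $a=\dim W_j$. Then
$$O(st)\ge f_S(y)-f_S(0)\ge-(n-1)aT+(1-\varepsilon)(s-a)T\ge(s-na-\varepsilon s)T.$$
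As $r\ge Ct$, we obtain $\dim W_j\ge(1-2\varepsilon)s/n$.

Give $S\otimes\R$ the inner product $\la\delta^0,B\ra$. For $\delta\in\mathcal E$, let $A_\delta$ be the self-adjoint operator that represents $\la\delta,B\ra$. Its eigenvalues lie in $[-1,1]$. The form $\la\delta-\xi_j(\delta)\delta^0,B\ra$ involves only the $B_i$ with $i\ne j$. By the Cauchy--Schwarz inequality,
$$|(A_\delta-\xi_j(\delta))v|\ll e^{-\varepsilon T/2}|v|\qquad(v\in W_j).$$
The same inequality shows that unit vectors in different spaces $W_j$ have inner product $O(e^{-\varepsilon T/2})$. In particular the sum of the $W_j$ is direct.

Apply the min-max principle to $(A_\delta-\xi_j(\delta))^2$ on $W_j$, and to $\prod_j(A_\delta-\xi_j(\delta))^2$ on $\bigoplus_jW_j$. With $\eta=e^{-cr}$ for a suitable $c$, we find:
\begin{itemize}
\item for each $j$, at least $(1-2\varepsilon)s/n$ eigenvalues are within $\eta$ of $\xi_j(\delta)$;
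\item at most $2\varepsilon s$ eigenvalues are farther than $\eta$ from every $\xi_i(\delta)$.
\end{itemize}

\medskip
\emph{Step 2: a factor of small degree.} The eigenvalues are the roots of the integral polynomial $\det\bigl(2\la X\delta^0-\delta,B\ra\bigr)$, computed on a basis of $S\cap L$. Its leading coefficient is at most $e^{C_2st}$.

Fix $j$. For each primitive irreducible factor, let $\nu$ be its degree and $\ell\geq 1$ its leading coefficient. Let $m$ be the number of its roots within $\eta$ of $\xi_j(\delta)$, and let $m'$ be the number of its roots farther than $\eta$ from every $\xi_i(\delta)$. Summing over the factors with multiplicity gives
$$\sum\Bigl(m-m'-\frac\nu{2n}-\frac{\log\ell}{4nC_2t}\Bigr)\ge s\Bigl(\frac{1-2\varepsilon}n-2\varepsilon-\frac1{2n}-\frac1{4n}\Bigr)>0.$$
So some factor has $m>m'$, $\nu<2nm$ and $\log\ell\ll mt$. Its discriminant is a nonzero integer, whence
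$$1\le\ell^{2\nu}\,2^{\nu^2}(2\eta)^{m(m-1)}\le e^{O(m^2t)}(2\eta)^{m(m-1)}.$$
Since $r\ge Ct$, this forces $m=1$, and then $m'=0$.

We have found an algebraic number $\theta_j(\delta)$ within $\eta$ of $\xi_j(\delta)$. It has degree less than $2n$ and denominator at most $e^{O(t)}$. Each of its conjugates is real and within $\eta$ of some $\xi_i(\delta)$.

By taking norms we get the following form of Liouville's inequality. Consider a linear combination of boundedly many of these numbers and their conjugates, with bounded integral coefficients. If it is $O(\eta)$, then it is zero.

\medskip
\emph{Step 3: the vectors.} Define $p^{(j)}\in\Lambda\otimes\overline\Q$ by $\la\delta^k,p^{(j)}\ra=\theta_j(\delta^k)$ for $1\le k\le n$. Then
\begin{equation}\label{close}
\|p^{(j)}-\hat e_j\|_0\le e^{O(t)}\eta,
\end{equation}
so these vectors are linearly independent. Liouville's inequality gives $\la\delta(u),p^{(j)}\ra=\theta_j(\delta(u))$ for $1\le u\le n^2$.

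Let $\tau$ be a Galois automorphism. For each $u$, the number $\la\delta(u),\tau p^{(j)}\ra$ is within $\eta$ of $\la\delta(u),\hat e_i\ra$ for some $i$. One index $i$ occurs for at least $n$ values of $u$. Inverting a Vandermonde matrix, we get $\la\delta^k,\tau p^{(j)}-\hat e_i\ra\ll\eta$ for all $k$. Hence $\tau p^{(j)}=p^{(i)}$, again by Liouville's inequality.

Thus the Galois group permutes the $p^{(j)}$. Multiply them by a common denominator of size at most $e^{O(t)}$. If the action is transitive, then by \eqref{close} they form a frame as required in \eqref{local}.

\medskip
\emph{Step 4: transitivity.} Otherwise there is a Galois stable set $I$ of indices whose size $k$ satisfies $n/2\le k<n$. Let $\Pi$ be the projection onto the span of the $p^{(i)}$ with $i\in I$, along the remaining ones. It is defined over $\Q$ with respect to $\Lambda$. Let $D_0$ be the square of the determinant of the $p^{(j)}$ in a basis of $\Lambda$. This is a positive integer of size at most $e^{O(t)}$, and $D_0\Pi\Lambda\subset\Lambda$.

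Apply $D_0\Pi$ to our basis of $\Lambda$. By \eqref{close} we obtain $k$ independent vectors of $\Lambda$ of size at most $e^{O(t)}$, whose coordinates outside $I$ are at most $e^{O(t)}\eta$ in absolute value.

Let $y$ have coordinates $(n-k)T'$ on $I$ and $-kT'$ elsewhere. Here $T'\asymp r$ is chosen so that $|y|\le r$ and $e^{nT'}\le1/\eta$. The vectors just found, and the basis itself, give
$$m_k(y)\le-(n-k)T'+O(t),\qquad m_n(y)\le kT'+O(t).$$
By \eqref{mink} it follows that $m_{k+1}(y)\ge kT'-O(t)$. Therefore $g_k(y)\ge nT'-O(t)>\rho_0$, which contradicts (H1).
\end{proof}

\section{Growth of the rank}\label{sec:growth}

We keep the assumptions of Section \ref{sec:windows}. Let $(L,Q)$ be a positive map of rank at most $N$ into $\Lambda$. We now need only a weak form of universality:
\begin{itemize}
\item[(H3)] for every $x\in\cD$ there is a nonzero $v\in L$ with $q_x(v)\le e^{m_n(x)+\rho_0}$.
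\end{itemize}

\begin{prop}\label{growth}
There is a constant $\kappa\ge2$ with the following property. If {\rm (H1)--(H3)} hold on $\cD=\cB(0,2\kappa\lambda_0)$ and $\lambda_0/3\le\omega(0)\le\lambda_0$, then $\lambda_0\ll N^C\rho_0$.
\end{prop}

\begin{proof}
Let $A$ be a large constant. We consider only scales $\rho\ge C_3\rho_0$, where $C_3\ge A$ is large, and we may assume that $\lambda_0$ is such a scale. Call $x\in\cD$ \emph{$\rho$-regular} if $\omega(x)\le\rho$ and no frame $P$ of height at most $\rho/A$ satisfies $h_P(x)<-\rho$.

By Lemma \ref{basic}b) and c) we can fix $A$ so that such a frame, if it exists, is unique and forces $\omega(x)<\rho/3$. In particular, $0$ is $\lambda_0$-regular. Together with Lemma \ref{basic}a), this also shows that the points that are not $\rho$-regular form a disjoint union of open sets, each belonging to one window or one frame. Hence:
\begin{equation}\label{connected}
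\begin{gathered}
\text{on a connected subset of $\cD$ without $\rho$-regular points,}\\
\text{$h_Z<0$ for a single $\rho$-obstacle $Z$.}
\end{gathered}
\end{equation}

If $x_0$ is $\lambda$-regular and $Z$ is a $(\lambda/A)$-obstacle, then $h_Z(x_0)\ge-O(\lambda)$. For frames this holds by definition, and for windows by \eqref{hlower}. Moving along the slope of a piece that is maximal at $x_0$, we find a point $z$ with
\begin{equation}\label{exit}
|z-x_0|\le(\kappa-1)\lambda,\qquad h_Z(z)\ge\lambda,
\end{equation}
for a suitable constant $\kappa\ge2$. This fixes $\kappa$.

Let $M(x,\rho)$ be the $\Q$-span of all $v\in L$ with $q_x(v)\le e^{2\kappa\rho}$. By (H3) it is nonzero when $x$ is $\rho$-regular. We prove the following for a large constant $b$.

\medskip
\emph{Claim. Let $x_0$ be $\lambda$-regular with $\cB(x_0,\kappa\lambda)\subset\cD$, and suppose that $\rho=\lambda/b\ge C_3\rho_0$. Then there is a $\rho$-regular $x\in\cB(x_0,\kappa\lambda)$ with}
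$$\dim M(x,\rho)\le(1-1/b)\dim M(x_0,\lambda).$$

Starting from $0$ and $\lambda_0$, the claim can be applied $j$ times whenever $b^j\le\lambda_0/(C_3\rho_0)$. All balls involved lie in $\cD$ because $b\ge2$. We obtain $1\le(1-1/b)^jN$, and the proposition follows.

\medskip
Suppose that the claim fails. Put $S=M(x_0,\lambda)$ and $s=\dim S$, and let $X$ be the set of $\rho$-regular points of $\cB(x_0,\kappa\lambda)$.

For $x\in X$ the forms $q_x$ and $q_{x_0}$ agree up to a factor $e^{\kappa\lambda}$. Hence $M(x,\rho)\subset S$. Take a basis of $M(x,\rho)$ consisting of vectors of $L$ with $q_x\le e^{2\kappa\rho}$. It can be completed to a basis of $S$ by at most $s/b$ vectors of $L$ with $q_x\le e^{3\kappa\lambda}$. Hadamard's inequality gives $f_S(x)\le5\kappa\rho s$. By convexity,
\begin{equation}\label{hull}
f_S\le5\kappa\rho s\quad\text{on the convex hull of }X.
\end{equation}
It is essential that the constant here does not depend on $b$.

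Proposition \ref{rigid} now provides constants $C_4,C_5\ge1$, independent of $b$, with the following property.
\begin{itemize}
\item[$(*)$] Let $\Omega$ be a convex set that meets $X$ and whose $C_4\rho$-neighbourhood lies in the convex hull of $X$. Then $h_P<0$ on $\Omega$ for some frame $P$ of height at most $C_5\rho$.
\end{itemize}
We choose, in this order, a large constant $D$, a length $\ell$ with $\ell/\rho$ a constant much larger than $D$, and finally $b$ much larger than $\ell/\rho$ and $AC_5$.

\medskip
\emph{Case 1: there is no $C_5\rho$-obstacle $Z$ with $h_Z<0$ on a ball of radius $\ell$ contained in $\cB(x_0,\lambda)$.}

By \eqref{connected}, every such ball meets $X$. So every open half-space whose boundary meets $\cB(x_0,\lambda/2)$ contains a point of $X$. It follows that the convex hull of $X$ contains $\cB(x_0,\lambda/2)$. Applying $(*)$ to $\Omega=\cB(x_0,\ell)$ contradicts the assumption of this case.

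\medskip
\emph{Case 2: some $C_5\rho$-obstacle $Z$ has $h_Z<0$ on $\cB(y,\ell)\subset\cB(x_0,\lambda)$.}

Take $z$ as in \eqref{exit}. Then $h_Z>0$ on $\cB(z,\ell)$. Consider the segments from $y+u$ to $z+u$, where $u$ runs through the disc of radius $\ell$ about $0$ orthogonal to $z-y$. Each of them meets a facet of the polyhedron $\{h_Z\le0\}$, and there are boundedly many facets. So for one facet, the corresponding convex set of vectors $u$ has volume $\gg\ell^{n-2}$. Since this set has diameter at most $2\ell$, it contains a disc of radius $\gg\ell$. The facet itself therefore contains a disc of radius $\gg\ell$ whose centre $w$ lies on one of these segments. In particular $\cB(w,\ell)\subset\cB(x_0,\kappa\lambda)$.

Let $\psi$ be the piece of $Z$ that defines this facet. Pieces that are not constant on the facet are at most $-c\ell$ at $w$. By \eqref{slopes}, any other constant piece has the slope opposite to that of $\psi$, and so it is negative where $\psi>0$. Hence $h_Z=\psi$ on $\cB(w,c\ell)\cap\{\psi>0\}$.

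In this half-ball take three discs $\Sigma_i\subset\{\psi=iD\rho\}$, $i=1,2,3$, of the same radius $\asymp\ell$, with centres on the normal through $w$. Apply Lemma \ref{adjacent} with $t=3D\rho$, together with \eqref{connected}. It shows that every disc of radius $CD\rho$ contained in one of the $\Sigma_i$ meets $X$. As in Case 1, the convex hull of $X$ contains the three concentric discs of half the radius, and hence the cylinder that they span.

Let $\Omega$ be the disc concentric with $\Sigma_2$ of a quarter of its radius. It meets $X$, and its $C_4\rho$-neighbourhood lies in the cylinder because $D$ is large. By $(*)$, some frame $P$ of height at most $C_5\rho\le3D\rho$ has $h_P<0$ on $\Omega$. But $h_Z=2D\rho$ on $\Omega$, which contradicts Lemma \ref{adjacent}. This proves the claim.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

It remains to remove the hypothesis (H2). We do this by passing to quotient lattices.

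\begin{proof}[Proof of Theorem \ref{geometric}]
Put $g_0=\infty$ and
$$E_k=\sup_{x\in\R^d}\min\bigl(g_k(x),\,m_d(x)-m_{k+1}(x)\bigr)\qquad(0\le k<d).$$
We show by descending induction that $E_k\ll N^C$. The case $k=0$ is the theorem. For $k\ge(d-1)/2$ the bound follows from Proposition \ref{upper}.

Let $k<(d-1)/2$ and $n=d-k\ge3$. Choose $\rho_0\ll N^C$, with $\rho_0\ge N$, that exceeds by a large constant all $E_j$ with $j>k$ and all gaps $g_j(x)$ with $j>d/2$. Choose $\lambda\ll N^C$ larger than the bound in Proposition \ref{growth} and than a large multiple of $\rho_0$. Put $G=C_6N\lambda$ with $C_6$ large. We assume that $E_k>G$ and derive a contradiction.

At some $x$ we then have $g_k(x)>G$, and one of the later gaps exceeds $G/d$. By Lemma \ref{adapted}b) we can move $x$ so that this later gap is $\lambda/2+O(1)$, all other later gaps are $O(1)$, and $g_k(x)\ge G-O(1)$. Rescale so that $x=0$.

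If $k=0$, normalize $\Lambda$ to covolume $1$. Then (H1) holds because $d$ is odd, and (H2) holds because $E_j<\rho_0$ for $j\ge1$. For every $x$ there is $\alpha\in\Lambda\cap\R_{>0}^d$ with $\|\alpha\|_x\ll e^{m_d(x)}$, and this gives (H3). So Proposition \ref{growth} contradicts the choice of $\lambda$.

\medskip
Now let $k\ge1$ and $U=U_k(0)$, and take $I,J,\phi$ from Lemma \ref{adapted}a). Multiply by a scalar so that $\Lambda'=\phi(\Lambda)\subset\R^J\cong\R^n$ has covolume $1$. Write $m'_l$ for its logarithmic minima. By Lemma \ref{subquot}, the spread of $\Lambda'$ at $0$ is $\lambda/2+O(1)$, and the logarithmic minima of $\Lambda\cap U$ at $0$ are at most $-G+O(\lambda)$.

Let $\cD=\cB(0,2\kappa\lambda)\subset\R^J$. On $\cD$ all $m'_l$ are $O(\lambda)$. For $y\in\cD$, let $x(y)$ have coordinates $-2\kappa\lambda$ on $I$ and $y$ on $J$. Lemmas \ref{subquot} and \ref{adapted} give
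$$m'_l(y)=m_{k+l}(x(y))+O(1).$$
If $l\ge n/2$, then $k+l>d/2$. Hence $\Lambda'$ satisfies (H1) on $\cD$. It also satisfies (H2), since two gaps larger than $\rho_0$ would make some $E_j$ with $j>k$ too large. Both statements remain true if the minima are changed by $O(1)$.

We must construct a positive map into a small perturbation of $\Lambda'$. For each $y\in\cD$ choose $\alpha'\in\Lambda'$ with positive coordinates
$$\alpha'_j\asymp e^{y_j+m'_n(y)}=e^{O(\lambda)}.$$
Since the minima of $\Lambda\cap U$ are so small, $\alpha'$ lifts to $\alpha\in\Lambda$ with $0<\alpha_i\le e^{-G/2}$ for $i\in I$. Then $\alpha_j=\alpha'_j+O(e^{-G/2})>0$ for $j\in J$, and so $\alpha=Q(v_y)$ for some $v_y\in L$.

Let $M$ be the group generated by all $v_y$. Choose among them a basis $v_1,\dots,v_m$ of $M\otimes\Q$, and let $|v|$ be the Euclidean norm of the coefficient vector of $v$. As $m\le N\le\lambda$, we have on $M\otimes\R$
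\begin{equation}\label{tiny}
Q_i(v)\le Ne^{-G/2}|v|^2\quad(i\in I),\qquad Q_j(v)\le e^{O(\lambda)}|v|^2\quad(j\in J).
\end{equation}

Take $\delta\in(\Lambda')^*$ with $1\le\delta_j\le e^{O(\lambda)}$ for all $j$, and put $F(v)=\la\delta,\phi(Q(v))\ra$. By \eqref{phi} and \eqref{tiny},
\begin{equation}\label{F}
\Bigl|F(v)-\sum_{j\in J}\delta_jQ_j(v)\Bigr|\le e^{O(\lambda)-G/2}|v|^2.
\end{equation}
The Gram matrix of $2F$ in our basis has integral entries of size at most $e^{O(\lambda)}$. The product of its nonzero eigenvalues is a nonzero integer, so each of them has absolute value at least $e^{-O(N\lambda)}$. For large $C_6$, \eqref{F} therefore shows that $F$ is positive semidefinite.

By Cramer's rule, the radical of $F$ is spanned by vectors $z\in M$ with $|z|\le e^{O(N\lambda)}$. For these, \eqref{tiny} and \eqref{F} give $\|Q(z)\|_0\le e^{O(N\lambda)-G/2}$. By the Cauchy--Schwarz inequality, the vectors $2\phi(B(z,v_a))\in\Lambda'$ have norm at most $e^{O(N\lambda)-G/4}$. This is smaller than the first minimum of $\Lambda'$, so they vanish. Consequently $\phi\circ Q$ descends to the quotient $L'$ of $M$ by the radical of $F$. The module $L'$ is free of rank at most $N$, and $F$ is positive definite on $L'\otimes\R$.

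Every class in $L'\otimes\R$ has a representative $v$ with $|v|^2\le e^{O(N\lambda)}F(v)$. By \eqref{phi} and \eqref{tiny},
$$\phi_j(Q(v))\ge-e^{-G/3}F(v)\qquad(j\in J).$$
Define
$$\Theta(z)=z+e^{-G/3}\la\delta,z\ra(1,\dots,1).$$
Then $Q'=\Theta\circ\phi\circ Q$ has positive semidefinite coordinates. Since $\Theta$ is invertible and $F$ is definite, these coordinates vanish simultaneously only at $0$. So $(L',Q')$ is a positive map into $\Theta\Lambda'$.

The map $\Theta$ differs from the identity by $O(e^{-G/4})$. It changes the covolume, and each norm $\|\cdot\|_y$ with $y\in\cD$, by a factor between $1/2$ and $2$. Thus $\Theta\Lambda'$ satisfies (H1) and (H2), and its spread at $0$ lies in $[\lambda/3,\lambda]$. The images of the $v_y$ in $L'$ are nonzero and verify (H3). Once more Proposition \ref{growth} contradicts the choice of $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
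Let $\co\subset K$ be an order of discriminant $\Delta$, embedded in $\R^d$ by the real embeddings of $K$. Its dual lattice is the codifferent, whose nonzero elements have nonzero conjugates. A universal $\co$-lattice of rank $r$ is a positive map of rank $N=dr$ into $\co$, and its image contains all totally positive elements. Theorem \ref{geometric} gives $\omega(0)\ll r^C$.

On the other hand $m_1(0)=0$, because $1\in\co$ and every nonzero algebraic integer has a conjugate of absolute value at least $1$. By \eqref{mink},
$$\tfrac12\log\Delta\le d\,\omega(0)+O(1)\ll r^C.\qedhere$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary}]
The diagonal form whose coefficients are the elements of a finite criterion set is universal. This gives the first bound.

For the second we use the construction in \cite{KT}. Write a totally positive integer as a sum of indecomposables, and group the terms by their classes modulo squares of units. Each class contributes a fixed representative multiplied by a sum of squares. By \cite{KY1}, every sum of squares in $\co_K$ is a sum of $O_d(1)$ squares. Repeating each representative $O_d(1)$ times therefore gives a universal diagonal form. Since the squares of units have index at most $2^d$ among the totally positive units, Theorem \ref{main} applies.
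\end{proof}

\textbf{Concluding remarks:}

(1) The parity of $d$ is needed to verify (H1) for $\Lambda$ itself, since Proposition \ref{upper} says nothing about the middle gap $g_{d/2}$. Two windows of dimension $d/2$ can have opposite slopes, so \eqref{slopes} is no longer available. We make no claim in even degree. For $d=2$ the conclusion of Theorem \ref{main} is false by \cite{Ki}.

(2) The exponent given by the proof is very small, and we have not tried to optimize it. We do not know whether $R(K)$ is bounded below by a positive power of $\Delta_K$ for all fields of a given odd degree, even for $d=3$.

\end{document}
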